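# Exact Distance Queries in Linear Space

Claude

*Autonomous unpublished manuscript*

**Abstract**

There are two elementary ways to answer exact distance queries in a weighted graph with $n$ vertices and $m$ edges: tabulate all $n^2$ distances, or keep the graph and spend time $\tilde O(m)$ per query. Agarwal, Godfrey and Har-Peled showed that linear space and faster queries are compatible in undirected graphs if answers may be off by a factor of 2. We show that, for a wide range of densities, no error is needed and the graph may be directed.

For every weighted directed graph and every $n^{3/2}\le S\le n^2$, we construct an oracle of size $O(m+S)$ that returns the exact distance and a shortest path in worst-case time $\tilde O(n+mn^3/S^2)$. Thus size $O(m)$ gives query time $\tilde O(n^3/m)$, which is polynomially faster than Dijkstra's algorithm whenever $m\ge n^{3/2+\Omega(1)}$. Size $O(n\sqrt m)$ gives query time $\tilde O(n)$ at every density. To our knowledge, these are the first exact oracles for general graphs whose query time is polynomially below $m$ while their size is linear, or even polynomially below $n^2$.

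A second construction covers every polynomial average degree. For $m\ge n^{1+\Omega(1)}$, it has size $O(m)$ and query time $m^{1-\Omega(1)}$. It is exact for paths with a bounded number of edges, and it gives stretch $1+\varepsilon$ for all pairs in undirected graphs.

## 1 Introduction

A distance oracle is judged by its size, its query time and its *stretch*, the largest ratio between a reported distance and the true one. Thorup and Zwick [27] obtained stretch $2k-1$ with size $O(kn^{1+1/k})$ and query time $O(k)$. Their matching lower bound, which in general assumes the girth conjecture, only says that certain graphs cannot be compressed. It says nothing once the oracle has room for the graph itself.

Agarwal, Godfrey and Har-Peled [5] studied this remaining regime, in which query time is the resource that matters. Write $\Delta=m/n$. They obtained stretch 2 with size $O(m+n^2/\alpha)$ and query time $O(\alpha\Delta)$, and hence oracles of linear size with constant stretch. They asked for a description of the whole trade-off between space, stretch and time.

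Later work reduced the stretch below 2, but the query time grows quickly as the stretch approaches 1. For stretch $1+1/k$ it is $O((\alpha\Delta)^k)$ [3]. At linear size we have $\alpha\Delta=n$, so stretch $3/2$ already costs as much as a search of the whole graph. For exact distances, and for directed graphs at any stretch, we know of no polynomial improvement on the two elementary solutions. This leaves a basic question:

> *Can a data structure no larger than the graph find shortest paths polynomially faster than a search of the graph?*

### 1.1 Our contributions

**Exact distance oracles.** We answer the question affirmatively for all weighted directed graphs with $m\ge n^{3/2+\Omega(1)}$ edges. More generally, for every weighted directed graph and every $1\le\alpha\le\sqrt n$, Theorem 1 gives an exact, path-reporting oracle with

$$\text{size } O(m+n^2/\alpha)\qquad\text{and worst-case query time } \tilde O(n+\alpha^2\Delta).$$

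Apart from the additive term $n$, this is the trade-off previously known for stretch $5/3$ in undirected graphs [3]. In particular:

- For $m\ge n^{3/2}$, size $O(m)$ allows query time $\tilde O(n^3/m)$. The size is optimal up to the word length, since an exact oracle determines the edges of an unweighted graph.
- For every $m$, size $O(n\sqrt m)$ allows query time $\tilde O(n)$. This is the worst-case length of the reported path, up to logarithmic factors. The size is truly subquadratic whenever $m$ is.

**Sparser graphs.** Our second oracle returns the exact length of the shortest path with at most $h$ edges (Theorem 2). For constant $h$ and any integer $s\ge2$, it has size $O(m+ns^h\log n)$ and query time $\tilde O(m/s)$. Together with known hopsets, it gives linear size, stretch $1+\varepsilon$ and query time $m^{1-\delta}$ for every weighted undirected graph with $m\ge n^{1+\gamma}$, where $\delta=\delta(\gamma,\varepsilon)>0$ (Theorem 3).

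**What remains open.** We do not settle the question that [5] ranks highest: whether near-linear size and polylogarithmic query time allow constant stretch. Our query times are polynomial. Theorem 1 gives no speed-up when $m=\tilde O(n)$, and it needs superlinear size when $m$ is below $n^{3/2}$.

**Roadmap.** We review earlier work in §2, fix notation in §3 and explain the ideas in §4. Three general lemmas are collected in §5. The exact oracle is in §6, the oracle for paths with few edges is in §7, and stretch $1+\varepsilon$ is in §8. We list open problems in §9.

## 2 Related Work

**Lower bounds.** Sommer, Verbin and Yu [26] proved that stretch $k$ with $t$ probes requires size $n^{1+\Omega(1/kt)}$ on sparse graphs. Pătraşcu and Roditty [24] derived stronger bounds for constant query time from a set intersection conjecture. Kadria and Roditty [21] give tight bounds for pivot-based oracles. Lower bounds obtained by short cycle removal [1, 2, 20] concern preprocessing time, and two of the hypotheses behind them, 3SUM and APSP, have now been refuted [6]. None of these bounds applies to the parameters considered here.

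Closer to our setting, Eden, Indyk and Xu [10] showed that on some weighted graphs, A\* guided by vertex labels of length $o(n^a)$ must scan $\Omega(n^{1-a})$ vertices on an average query.

**Upper bounds.** Table 1 compares our results with the closest earlier ones. Stretch below 2 was studied in [3, 4]. Chechik, Lifshitz, Kadria and Roditty [7] obtain stretch $6k/5+7$ with size $\tilde O(mn^{1/k})$ and query time $\tilde O(n^{1/k})$. Exact oracles of almost linear size are known for planar graphs [22]. Reachability within a bounded number of edges was studied as a space–time trade-off problem by Goldstein, Kopelowitz, Lewenstein and Porat [14]. Without preprocessing, bidirectional Dijkstra is instance-optimal on weighted multigraphs [15], and it may read the whole graph.

**Table 1:** Oracles for general weighted graphs. Here $\Delta=m/n$; the parameters $k$, $h$, $\gamma$, $\varepsilon$ are constants; and $\delta>0$ depends on $\gamma$ and $\varepsilon$.

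| Reference | Space | Stretch | Query time | Remarks |
|---|---|---|---|---|
| Full table | $O(n^2)$ | 1 | $O(1)$ | directed |
| Dijkstra | $O(m)$ | 1 | $\tilde O(m)$ | directed |
| [5] | $O(m+n^2/\alpha)$ | 2 | $O(\alpha\Delta)$ | undirected |
| [3] | $\tilde O(m+n^2/\alpha)$ | $5/3$ | $O(\alpha^2\Delta)$ | undirected |
| [3] | $\tilde O(m+n^2/\alpha)$ | $1+1/k$ | $O((\alpha\Delta)^k)$ | undirected |
| **§6** | $O(m+n^2/\alpha)$ | 1 | $\tilde O(n+\alpha^2\Delta)$ | directed, $\alpha\le\sqrt n$ |
| **§6** | $O(m)$ | 1 | $\tilde O(n^3/m)$ | directed, $m\ge n^{3/2}$ |
| **§6** | $O(n\sqrt m)$ | 1 | $\tilde O(n)$ | directed |
| **§7** | $O(m+ns^h\log n)$ | 1 | $\tilde O(m/s)$ | directed, at most $h$ edges |
| **§8** | $O(m)$ | $1+\varepsilon$ | $\tilde O(m^{1-\delta})$ | undirected, $m\ge n^{1+\gamma}$ |

**Techniques we build on.** The search in §6 is A\* [16] with the landmark lower bounds of Goldberg and Harrelson [13], known as ALT. We evaluate those bounds lazily, as in lazy A\* [28]. Our probabilistic estimates are backwards analysis in the style of Clarkson and Shor [8] and Seidel [25]; the harmonic sum is the one familiar from Cohen's least-element lists [9]. The new ingredients are:

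- a symmetry between the query source and the landmarks, which bounds the work of ALT on every graph;
- a choice of landmarks for each target, which makes that bound hold for every query;
- the cascade of partial searches in §7.

## 3 Notations and Definitions

The input is a directed graph $G=(V,E)$ with $n$ vertices and $n\le m\le n^2$ edges. Edge lengths $\lambda(e)$ are integers in $\{0,\dots,W\}$. We use the word RAM, with words long enough to hold $n$ and $W$, and we measure size in words. The notation $\tilde O$ hides factors polylogarithmic in $n$ and, in §7 and §8, one factor of $\log(nW)$.

We write $d(u,v)$ for the distance from $u$ to $v$ and $\deg(w)$ for the out-degree of $w$. We write $d_h(u,v)$ for the least length of a path from $u$ to $v$ with at most $h$ edges. When shortest paths are unique, $P(u,v)$ is the shortest path from $u$ to $v$, and $T_u$ is the shortest path tree rooted at $u$. Throughout, $L=\lceil\log_2 n\rceil$.

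All our constructions run in expected polynomial time. The size bounds always hold, and the query algorithms are deterministic and always correct.

## 4 Overview of our schemes

Suppose that we know the distances from a landmark $\ell$ to all vertices. Then $d(w,v)\ge d(\ell,v)-d(\ell,w)$ for all $w$ and $v$. With proper treatment of ties, an A\* search from $u$ to $v$ that uses this bound expands $w$ only if

$$d(u,v)-d(u,w)\;>\;d(\ell,v)-d(\ell,w).$$

The two sides are the same function, evaluated at $u$ and at $\ell$. If $u$ and $j$ landmarks are drawn independently from one distribution, then $u$ beats all the landmarks with probability at most $1/(j+1)$. So the search scans only a $1/(j+1)$ fraction of the edges on average, whatever the graph.

Two obstacles remain. First, evaluating $j$ bounds at every vertex would cancel the saving. We evaluate them one at a time and stop once the vertex is ruled out. The same symmetry shows that this takes $O(\log j)$ evaluations per vertex on average.

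Second, a query need not be random. For each target $v$, we therefore consider the set $U$ of sources that are still slow, and we use only those landmarks that lie in $U$. A random member of $U$ is again symmetric to the landmarks, so half of $U$ becomes fast. We repeat this until $U$ is small enough to tabulate. With $b$ words per vertex we can afford about $b$ landmarks and $b$ tabulated sources per target. A set of more than $b$ sources contains about $b^2/n$ landmarks, and this is the speed-up.

For $b<\sqrt n$, the slow sources of a target may contain no landmark. In §7, each target instead stores a sample of its own slow sources, without their distance tables. The query recomputes parts of those tables. A large group of samples prunes the searches of a smaller group at the first edge, that group prunes a still smaller one at the second edge, and so on. The last group is the query source alone.

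## 5 Ties and Exceptional Sources

We first remove ties between paths.

**Lemma 1.** *Let $H$ be a directed graph with $N$ vertices, $m_H$ edges and nonnegative integer lengths $\lambda$. In expected polynomial time we can find an integer $M=\mathrm{poly}(N,m_H)$ and lengths $\lambda'(e)=M\lambda(e)+r(e)$, with $1\le r(e)\le M$, such that all shortest paths under $\lambda'$ are unique. They are also shortest under $\lambda$, and the distances satisfy $d=\lfloor d'/M\rfloor$.*

**Proof:** Let $R=2N^2m_H$ and $M=NR$, and draw the $r(e)$ independently and uniformly from $\{1,\dots,R\}$. The values $r(e)$ on a simple path sum to less than $M$. This gives the last sentence of the lemma.

The isolation lemma [23] states that, under such random weights on a ground set of size $m_H$, any nonempty family of subsets has a unique lightest member with probability at least $1-m_H/R$. Apply it to the simple $\lambda$-shortest paths between each pair. With probability at least $1/2$, it succeeds for all pairs. We can check this in polynomial time and repeat if necessary. □

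The next lemma is the symmetry used in both oracles.

**Lemma 2.** *Let $x_0,\dots,x_r$ be independent and identically distributed, and let $f$ take values in a totally ordered set. The probability that $f(x_0)>f(x_i)$ for all $1\le i\le r$ is at most $1/(r+1)$. The same holds with $<$ in place of $>$.*

**Proof:** The $r+1$ events "$x_i$ is the strict maximum" are disjoint and equally likely. The same is true for the strict minimum. □

The last lemma turns average-case bounds into worst-case bounds with few exceptions.

**Lemma 3.** *Let $V\supseteq U_1\supseteq U_2\supseteq\cdots\supseteq U_{L+1}$ be random sets. Suppose that $E[\,|U_{i+1}|\mid U_i\,]\le|U_i|/2$ whenever $|U_i|>b$. Then $E[\,|U_{L+1}|\,]\le b+1$.*

**Proof:** Let $Z_i=|U_i|$ if $|U_i|>b$, and let $Z_i=0$ otherwise. Then $E[Z_{i+1}]\le E[Z_i]/2$, so $E[Z_{L+1}]\le n/2^L\le1$. Finally, $|U_{L+1}|\le b+Z_{L+1}$. □

## 6 Distance oracle for stretch 1

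Fix $n^{3/2}\le S\le n^2$. Add to $G$ a cycle through all vertices, with edges of length $nW+1$. A pair is unreachable in $G$ exactly when its new distance exceeds $nW$, and all other shortest paths are unaffected. Now apply Lemma 1. The number of edges has at most doubled, so for the rest of this section we may assume that $G$ is strongly connected, has positive lengths and has unique shortest paths.

### 6.1 Constructing the distance oracle

Set

$$b=\lceil S/n\rceil,\qquad K=\lceil b/L\rceil,\qquad B=2\Big(n\big(1+\ln(K+1)\big)+\frac{mn}{Kb}\Big).$$

For each *level* $i=1,\dots,L$, draw a sequence of $K$ *landmarks* independently and uniformly from $V$.

In §6.2 we describe a procedure Search$(u,v,\Lambda)$, which takes a list $\Lambda$ of landmarks, and we define its *work*. For each target $v$, put $U_1(v)=V$, and for $i=1,\dots,L$ define:

- $\Lambda_i(v)$, the subsequence of the level-$i$ landmarks that lie in $U_i(v)$;
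- $U_{i+1}(v)$, the set of $u\in U_i(v)$ for which Search$(u,v,\Lambda_i(v))$ has work greater than $B$.

The members of $U_{L+1}(v)$ are the *exceptions* of $v$. The oracle stores:

- The graph, as adjacency lists.
- For each landmark $\ell$, all distances $d(\ell,\cdot)$ and the tree $T_\ell$, with parent pointers and with preorder and postorder numbers. Ancestry in $T_\ell$ can then be tested in constant time.
- For each target $v$, the lists $\Lambda_1(v),\dots,\Lambda_L(v)$.
- For each target $v$, a sorted array of its exceptions $u$, each with $d(u,v)$ and the first edge of $P(u,v)$.

**Claim 1.** *The oracle has size $O\big(m+S+\sum_v|U_{L+1}(v)|\big)$.*

**Proof:** There are $LK\le b+L=O(b)$ landmarks, since $b\ge\sqrt n$. Each landmark takes $O(n)$ words. The lists of each target have total length at most $LK$. □

### 6.2 Answering distance queries

The search, shown in Algorithm 1, keeps three numbers for each vertex $w$:

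- an upper bound $g(w)$ on $d(u,w)$;
- a lower bound $\pi(w)$ on $d(w,v)$;
- the number $c(w)$ of landmarks tested at $w$ so far.

The *key* of $w$ is $g(w)+\pi(w)$. A vertex is *marked* when $\pi(w)$ is known to equal $d(w,v)$.

**Algorithm 1** Search$(u,v,\Lambda)$, where $\Lambda=(\ell_1,\dots,\ell_j)$ and $j\ge0$.

```
For all w:  g(w) ← ∞,  π(w) ← 0,  c(w) ← 0
g(u) ← 0;  mark v
Repeat
    Select an unexpanded vertex w of minimum key,
        preferring marked vertices in case of a tie
    If w is marked
        return g(w) + π(w)
    Else if c(w) < j                                    (test)
        c(w) ← c(w) + 1;   ℓ ← ℓ_{c(w)}
        π(w) ← max{ π(w), d(ℓ,v) − d(ℓ,w) }
        If w is an ancestor of v in T_ℓ, mark w
    Else                                                (expansion)
        Declare w expanded
        For each edge (w,y):  g(y) ← min{ g(y), g(w) + λ(w,y) }
```

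The *work* of the search is the number of tests, plus the number of expansions, plus the number of edges scanned. Using a binary heap, the search takes $O(n)$ time to start and $O(\log n)$ time per unit of work.

To answer a query $(u,v)$, we first look for $u$ among the exceptions of $v$, and return the stored distance if we find it. Otherwise, for $i=1,\dots,L$, we run Search$(u,v,\Lambda_i(v))$ and abandon it if its work exceeds $B$. We return the result of the first search that finishes. One of them does finish, because $u\in U_i(v)\setminus U_{i+1}(v)$ for some $i$.

### 6.3 Analysis

**Correctness.** Let

$$\Pi(w)=\max\Big\{0,\ \max_{1\le i\le j}\big(d(\ell_i,v)-d(\ell_i,w)\big)\Big\}.$$

At all times $\pi(w)\le\Pi(w)$, with equality once $c(w)=j$. By the triangle inequality, for all $x$ and $w$,

$$\Pi(w)\le d(w,v)\qquad\text{and}\qquad \Pi(x)\le d(x,w)+\Pi(w).\tag{1}$$

A finite value $g(w)$ is the length of a walk from $u$ to $w$, so $g(w)\ge d(u,w)$. If $w$ is marked, then $\pi(w)=d(w,v)$. Indeed, either $w=v$, or $w$ lies on $P(\ell,v)$ for a landmark $\ell$ that was tested at $w$.

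**Claim 2.** *When a vertex $w$ is expanded, $g(w)=d(u,w)$.*

**Proof:** We use induction on the number of expansions. Just before $w$ is expanded, let $x$ be the first unexpanded vertex of $P(u,w)$. Either $x=u$, or the predecessor of $x$ was expanded with its correct value. In both cases $g(x)=d(u,x)$. Since $w$ has minimum key, (1) gives

$$g(w)+\Pi(w)\le g(x)+\pi(x)\le d(u,x)+d(x,w)+\Pi(w)=d(u,w)+\Pi(w).\qquad\square$$

**Lemma 4.** *For every list $\Lambda$, Search$(u,v,\Lambda)$ returns $d(u,v)$. Every unmarked vertex that it selects has key strictly less than $d(u,v)$.*

**Proof:** The vertex $v$ is marked, so it is never expanded. At any selection, let $x$ be the first unexpanded vertex of $P(u,v)$. By Claim 2, $g(x)=d(u,x)$. Hence the key of $x$ is at most $d(u,x)+d(x,v)=d(u,v)$.

Suppose that the key of $x$ equals $d(u,v)$, that is, $\pi(x)=d(x,v)$. We show that $x$ is marked. If $\pi(x)=0$, then $x=v$, because lengths are positive. Otherwise some landmark $\ell$ tested at $x$ satisfies $d(\ell,x)+d(x,v)=d(\ell,v)$. Since shortest paths are unique, $x$ lies on $P(\ell,v)$, and that test marked it.

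So every selected vertex has key at most $d(u,v)$. If its key equals $d(u,v)$, then $x$ is marked and has the same key, and the tie rule forces the selected vertex to be marked. This proves the second statement.

Each selection of an unmarked vertex increases a counter or expands a vertex, so the search ends by selecting a marked vertex $w$. Its key is $g(w)+d(w,v)\ge d(u,v)$, and we have seen that it is at most $d(u,v)$. □

**Query time.** The following lemma holds in every graph and for every set of sources.

**Lemma 5 (Symmetry lemma).** *Fix a target $v$ and a nonempty set $U\subseteq V$. Let $u,\ell_1,\dots,\ell_j$ be independent and uniform in $U$. Then Search$(u,v,(\ell_1,\dots,\ell_j))$ expands at most $n/(j+1)$ vertices in expectation, and its expected work is at most*

$$n\big(1+\ln(j+1)\big)+\frac{m}{j+1}.$$

**Proof:** For a vertex $w$, define $f_w(x)=d(x,v)-d(x,w)$. For $0\le r\le j$, let $\mathcal E(w,r)$ be the event that $f_w(u)>f_w(\ell_i)$ for all $1\le i\le r$. By Lemma 2, this event has probability at most $1/(r+1)$.

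Suppose that $w$ is selected while it is unmarked and $c(w)=r$. This happens at most once for each pair $(w,r)$. By Lemma 4, for every $i\le r$,

$$d(u,w)+f_w(\ell_i)\le g(w)+\pi(w)<d(u,v).$$

Hence $\mathcal E(w,r)$ holds. The expected number of tests and expansions is therefore at most

$$\sum_{w}\sum_{r=0}^{j}\frac1{r+1}\le n\big(1+\ln(j+1)\big).$$

The vertex $w$ is expanded only if $\mathcal E(w,j)$ holds. So in expectation at most $n/(j+1)$ vertices are expanded, and at most $\sum_w\deg(w)/(j+1)=m/(j+1)$ edges are scanned. □

**Size.** It remains to count the exceptions.

**Lemma 6.** *For every target $v$, we have $E[\,|U_{L+1}(v)|\,]\le b+1$.*

**Proof:** Fix a level $i$ and condition on the landmarks of the earlier levels. This fixes $U=U_i(v)$. Suppose that $|U|>b$, and put $p=|U|/n>b/n$.

The length $J$ of $\Lambda_i(v)$ is binomial with parameters $K$ and $p$. Given $J$, the entries of the list are independent and uniform in $U$. Moreover,

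$$E\Big[\frac1{J+1}\Big]=\frac{1-(1-p)^{K+1}}{(K+1)p}\le\frac{n}{Kb}.$$

Let $u$ be uniform in $U$ and independent of the landmarks. By Lemma 5, the expected work of Search$(u,v,\Lambda_i(v))$ is at most $B/2$. By Markov's inequality, the work exceeds $B$ with probability at most $1/2$. Equivalently, the conditional expectation of $|U_{i+1}(v)|$ is at most $|U|/2$. Lemma 3 now applies. □

**Theorem 1.** *For every weighted directed graph and every $n^{3/2}\le S\le n^2$, there is an oracle of size $O(m+S)$ that returns the exact distance and a shortest path for any pair in worst-case time*

$$O\Big(\Big(n+\frac{mn^3}{S^2}\Big)\log^3n\Big).$$

**Proof:** One attempt at the construction runs at most $n^2L$ searches, each cut off after work $B$, so it takes polynomial time. By Lemma 6 and Markov's inequality, with probability at least $1/2$ it produces at most $2n(b+1)=O(S)$ exceptions. We repeat until this happens. Claim 1 then gives the size, and Lemma 4 gives correctness.

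Since $K\ge b/L$ and $b\ge S/n$, we have $B=O\big((n+mn^3/S^2)\log n\big)$. A query runs at most $L$ searches, each in time $O(B\log n)$.

To report the path, follow the stored first edges for as long as the current source is an exception of $v$. This takes $O(n\log n)$ time. Then query the remaining pair once, recording parent pointers. The successful search ends at a marked vertex $w$, and its parent pointers give the path up to $w$. If $w\ne v$, the rest of the path is read from the tree of the landmark that marked $w$. □

### 6.4 Storage versus computation

Setting $S=n^2/\alpha$ gives the trade-off stated in §1.1. For $m\ge n^{3/2}$, setting $S=m$ gives size $O(m)$ and query time $\tilde O(n^3/m)$. For example, a graph with $n^{7/4}$ edges has a linear-size exact oracle with query time $\tilde O(n^{5/4})$. Setting $S=n\sqrt m$, which lies between $\max\{m,n^{3/2}\}$ and $n^2$, gives query time $\tilde O(n)$.

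### 6.5 Discussion

**Random queries.** The restriction $S\ge n^{3/2}$ is needed only for the worst case. Take $U=V$ and $j=\lceil m/n\rceil$ in Lemma 5. Then, at every density, an oracle of size $O(m)$ answers queries exactly, and for each target its expected time on a uniformly random source is $O(n\log^2n)$. The expectation is over the source and the landmarks.

**Tightness for A\*.** Lemma 5 shows that labels of $O(j)$ words let A\* expand at most $n/(j+1)$ vertices on average in every graph. This matches the exponent in the lower bound of [10].

## 7 Distance oracle for paths with few edges

Fix integers $h\ge1$ and $s\ge2$. We may assume that $s^h\le n$, since otherwise the size bound we are aiming for allows a full table.

Form a layered graph whose layers $0,\dots,h$ are copies of $V$. Between consecutive layers, put a copy of every edge of $G$, and also an edge of length zero from each vertex to its next copy. There are $m'=m+n$ edges between consecutive layers, and every vertex outside the last layer has an outgoing edge.

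Apply Lemma 1 to this graph, and let $D$ denote the resulting distances. Sources are taken in layer 0 and targets in layer $h$, so $d_h(u,v)=\lfloor D(u,v)/M\rfloor$. All finite distances are integers between $0$ and some $D_{\max}=\mathrm{poly}(n)\cdot(W+1)$.

### 7.1 Constructing the distance oracle

Fix a target $v$. A *cascade* for $v$ consists of lists $A_1,\dots,A_{h-1}$ of sources that reach $v$, where $A_i$ has $s^{h-i}$ entries. With the cascade we store a sorted table $Y$. It contains $v$ and every vertex $y$ of $P(x,v)$ for every listed source $x$, each with the value $D(y,v)$.

**Pruned searches.** A cascade defines a *threshold* $\tau_i(y)$, given below, for each vertex $y$ in a layer $1\le i\le h-1$. The *pruned search* from a source $x$ with an integer *guess* $\theta$ starts with $F_0=\{x\}$ and $g_0(x)=0$. Its step $i$ scans the edges leaving $F_{i-1}$ and computes

$$g_i(y)=\min\{\,g_{i-1}(z)+\lambda'(z,y)\ :\ z\in F_{i-1},\ (z,y)\text{ is an edge}\,\},$$

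where the minimum of the empty set is $\infty$. If $i<h$, it then keeps

$$F_i=\{\,y\ :\ g_i(y)-\theta<\tau_i(y)\,\}.$$

Vertices with $g_i(y)=\infty$ are never kept. The values $g_i$ depend only on $x$, $\theta$ and $\tau_1,\dots,\tau_{i-1}$.

Write $g_i^x$ and $F_i^x$ for the outcome of the search from $x$ with the correct guess $\theta=D(x,v)$. The thresholds are defined in the order $i=1,\dots,h-1$ by

$$\tau_i(y)=\min_{x\in A_i}\big(g_i^x(y)-D(x,v)\big).\tag{2}$$

Thus each source in $A_i$ is searched for $i$ steps, and the result is used to prune the later lists in layer $i$. The thresholds are not stored. Each query recomputes their finite values.

For a source $u$ that reaches $v$, the *work* of $u$ is the number of edges scanned in computing all the thresholds and then running the $h$ steps of the search from $u$ with guess $D(u,v)$. We call $u$ *fast* for the cascade if its work is at most $B'=4hm'/s$.

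**The oracle.** Let $U_1(v)$ be the set of sources that reach $v$. For $t=1,\dots,L$, proceed as follows.

- If $|U_t(v)|\le s^h$, put $U_{t+1}(v)=U_t(v)$.
- Otherwise, draw a cascade whose entries are independent and uniform in $U_t(v)$. Let $U_{t+1}(v)$ be the set of members of $U_t(v)$ that are not fast for it.

The oracle stores the layered graph, all the cascades, and $D(u,v)$ for every *exception* $u\in U_{L+1}(v)$.

**Claim 3.** *The oracle has size $O\big(hm+hns^{h-1}\log n+\sum_v|U_{L+1}(v)|\big)$.*

**Proof:** Each target has at most $L$ cascades. A cascade lists at most $2s^{h-1}$ sources, and each source contributes $h+1$ entries to $Y$. □

### 7.2 Answering distance queries

Whenever the search from $u$ reaches a vertex $y\in Y$ in layer $i$, it records the *candidate* $g_i(y)+D(y,v)$. This is done before pruning, and it includes the vertex $u$ in layer 0. Every candidate is the length of a path from $u$ to $v$. Algorithm 2 finds the correct guess by binary search.

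**Algorithm 2** Query$(u,v)$ for paths with at most $h$ edges.

```
If u is an exception of v, return ⌊D(u,v)/M⌋ from the table
For each cascade of v
    Compute its thresholds; skip the cascade if this scans more than B' edges
    Binary search for the least high guess θ in {0, ..., D_max}, where θ is
        high if the pruned search from u with guess θ scans more than B' edges
        (in which case it is stopped) or records a candidate that is at most θ
    Run the pruned search from u once more with the final guess,
        again stopping after B' edges
Return ⌊C/M⌋, where C is the least candidate recorded (∞ if there is none)
```

For some cascades, being high may not be monotone in $\theta$. The binary search still stops after $O(\log D_{\max})$ rounds, and its candidates are still path lengths.

### 7.3 Analysis

**Correctness.** Fix a cascade and a source $u$ that reaches $v$.

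**Claim 4.** *If $\theta\le\theta'$, then each set $F_i$ of the search from $u$ with guess $\theta$ is contained in the corresponding set $F_i'$ for the guess $\theta'$.*

**Proof:** We show by induction that $F_i\subseteq F_i'$ and $g_i\ge g_i'$. This is clear for $i=0$. In step $i$, the value $g_i(y)$ is a minimum over a subset of the edges used for $g_i'(y)$, and each term is at least as large. So $g_i\ge g'_i$. If $g_i(y)-\theta<\tau_i(y)$, it follows that $g_i'(y)-\theta'<\tau_i(y)$. □

**Lemma 7.** *If $\theta\ge D(u,v)$, then the full pruned search from $u$ with guess $\theta$ records the candidate $D(u,v)$.*

**Proof:** Let $P(u,v)=(y_0,\dots,y_h)$, and let $y_k$ be its first vertex in $Y$. Such a vertex exists because $y_h=v$. We show by induction that $g_i(y_i)=D(u,y_i)$ for all $i\le k$, and that $y_i\in F_i$ for all $i<k$. The search then records $D(u,y_k)+D(y_k,v)=D(u,v)$.

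Both statements hold for $i=0$. If they hold for $i-1$, then $g_i(y_i)=D(u,y_i)$. Now suppose that $1\le i<k$, and let $x\in A_i$. Since $y_i\notin Y$, it does not lie on the unique shortest path from $x$ to $v$. Therefore

$$g_i^x(y_i)-D(x,v)\ \ge\ D(x,y_i)-D(x,v)\ >\ -D(y_i,v).$$

By (2), $\tau_i(y_i)>-D(y_i,v)$. On the other hand,

$$g_i(y_i)-\theta\le D(u,y_i)-D(u,v)=-D(y_i,v).$$

Hence $y_i\in F_i$. □

**Claim 5.** *Algorithm 2 returns $d_h(u,v)$.*

**Proof:** If $u$ does not reach $v$, no candidate is recorded. Exceptions are answered directly. Any other source $u$ is fast for some cascade of $v$, and that cascade is not skipped.

Consider the binary search for this cascade. If $\theta<D(u,v)$, then by Claim 4 the search scans at most $B'$ edges, and all its candidates exceed $\theta$. So $\theta$ is not high. If $\theta\ge D(u,v)$, then the search either exceeds its budget or, by Lemma 7, records $D(u,v)$. So $\theta$ is high.

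The binary search therefore ends at $\theta=D(u,v)$. The final run stays within its budget and records $D(u,v)$. No candidate from any cascade is smaller. □

**Size and query time.** The next lemma plays the role of Lemma 5.

**Lemma 8.** *Let $U$ be a set of more than $s^h$ sources that reach $v$. Let $u$ and all entries of a cascade be independent and uniform in $U$. Then the expected work of $u$ is at most $2hm'/s$.*

**Proof:** Put $A_h=(u)$, so that $A_i$ has $s^{h-i}$ entries for every $1\le i\le h$. An entry $x$ of $A_i$ scans the edges leaving $F_0^x,\dots,F_{i-1}^x$. We claim that, for $0\le j<i$,

$$E\Big[\sum_{y\in F_j^x}\deg(y)\Big]\le\frac{m'}{s^{h-j}},\tag{3}$$

where degrees are taken in the layered graph.

For $j=0$, the left side is the average degree of a member of $U$, which is at most $m'/|U|$.

For $j\ge1$, condition on $A_1,\dots,A_{j-1}$, and fix a vertex $y$ of layer $j$. The conditioning fixes $\tau_1,\dots,\tau_{j-1}$, and hence the function

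$$f(z)=g_j^z(y)-D(z,v),\qquad z\in U.$$

By (2), $y\in F_j^x$ exactly when $f(x)<f(z)$ for every entry $z$ of $A_j$. Since $j<i$, the source $x$ and the $s^{h-j}$ entries of $A_j$ are still independent and uniform in $U$. By Lemma 2, this event has probability at most $1/s^{h-j}$. Summing over $y$ with weights $\deg(y)$ proves (3).

The expected work is therefore at most

$$\sum_{i=1}^{h}s^{h-i}\sum_{j=0}^{i-1}\frac{m'}{s^{h-j}}=m'\sum_{i=1}^h\sum_{j=0}^{i-1}s^{\,j-i}\le\frac{hm'}{s-1}\le\frac{2hm'}{s}.\qquad\square$$

**Theorem 2.** *For every weighted directed graph and all integers $h\ge1$ and $s\ge2$, there is an oracle of size $O(hm+hns^h\log n)$ that returns $d_h(u,v)$ in worst-case time $O\big((1+hm/s)\log^2n\,\log(nW+n)\big)$.*

**Proof:** By Lemma 8 and Markov's inequality, a uniform member of $U_t(v)$ fails to be fast with probability at most $1/2$ whenever $|U_t(v)|>s^h$. By Lemma 3, each target has at most $s^h+1$ exceptions in expectation. We repeat the construction until there are at most $2n(s^h+1)$ exceptions in total. Claim 3 then gives the size, and Claim 5 gives correctness.

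A query examines at most $L$ cascades. For each one, it computes the thresholds once and performs $O(\log D_{\max})$ searches. Each of these computations scans at most $B'$ edges. Every listed source and every kept vertex has an outgoing edge, so all other operations can be charged to scanned edges. We keep the finite thresholds and labels in balanced search trees, at a cost of $O(\log n)$ per operation. □

### 7.4 Discussion

Let $h$ be constant. Choosing $s=\lfloor(\Delta/\log n)^{1/h}\rfloor$ gives size $O(m)$ and query time $\tilde O(m/\Delta^{1/h})$. For graphs with $m=O(n)$, choosing $s=\lceil n^{\eta/h}\rceil$ gives size $\tilde O(n^{1+\eta})$ and query time $\tilde O(n^{1-\eta/h})$, for any fixed $0<\eta<1$.

If every reachable pair is joined by a shortest path with at most $h$ edges, then these oracles return true distances. This includes all unweighted graphs of diameter at most $h$.

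## 8 Distance oracle for stretch $1+\varepsilon$

In this section $G$ is undirected and has positive lengths. A set $H$ of additional edges, each as long as the distance between its endpoints, is an *$(h,\varepsilon)$-hopset* if every connected pair $u,v$ is joined in $G\cup H$ by a path with at most $h$ edges and length at most $(1+\varepsilon)d(u,v)$.

We use the following result of Huang and Pettie [17], also obtained by Elkin and Neiman [11]. For every integer $k\ge1$ and every $0<\varepsilon<1$, every weighted undirected graph has an $(h,\varepsilon)$-hopset with $O(n^{1+1/(2^{k+1}-1)})$ edges and $h=O(k/\varepsilon)^k$. It can be constructed in expected polynomial time.

**Theorem 3.** *For all fixed $\gamma>0$ and $0<\varepsilon<1$, there is a $\delta>0$ with the following property. Every weighted undirected graph with $m\ge n^{1+\gamma}$ edges has an oracle of size $O(m)$, stretch $1+\varepsilon$ and worst-case query time $\tilde O(m^{1-\delta})$.*

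**Proof:** Choose a constant $k$ with $1/(2^{k+1}-1)\le\gamma$. The hopset then has $O(m)$ edges, and $h$ is a constant. Replace each edge of $G\cup H$ by two directed edges, and apply Theorem 2 with $s=\lfloor(\Delta/\log n)^{1/h}\rfloor$. This value is at least 2 for large $n$.

The size is $O(m)$, and the returned value lies between $d(u,v)$ and $(1+\varepsilon)d(u,v)$. The query time is $\tilde O(m/\Delta^{1/h})$. Since $\Delta\ge n^\gamma\ge m^{\gamma/2}$, we may take $\delta=\gamma/(2h)$. □

## 9 Conclusions

Exact shortest paths can be found in linear space without reading most of the graph. This holds for every weighted directed graph with polynomially more than $n^{3/2}$ edges, and for paths with a bounded number of edges at every polynomial average degree. Both results compare the query source with samples from the sources that are hard for the same target. Three problems remain.

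- Is there an exact oracle of linear size with query time $m^{1-\Omega(1)}$ whenever $m\ge n^{1+\Omega(1)}$? Theorem 1 needs $m$ above $n^{3/2}$, and Theorem 2 loses a factor of $s$ in size for each edge of the path.
- Is there an exact oracle of almost linear size with truly sublinear query time when $m=O(n)$? The term $n$ in Theorem 1 counts landmark tests, and adding landmarks does not reduce it.
- Can near-linear size and polylogarithmic query time give constant stretch? This question from [5] is still open.
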